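\documentclass[11pt,leqno]{article}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, times, bm, enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\gm}{{\mathbf G}_m}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\bpi}{\bm{\pi}^{\aone}}
\renewcommand{\O}{{\mathcal O}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
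\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Non-algebraic motivic vector bundles \\ on projective space}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Chern classes of a vector bundle of small rank on $\PP^n$ in characteristic $p$ satisfy congruences that are not implied by those of Schwarzenberger and are invisible to $\aone$-homotopy theory. We deduce that, for every $n\geq 5$ and suitable $p$, there are motivic vector bundles of rank $2$ on $\PP^n$ that are not algebraic. Likewise, there are topological vector bundles of rank $2$ on $\cplx\PP^n$ that admit no algebraic structure with good reduction at $p$.
\end{abstract}

\begin{footnotesize}
\setcounter{tocdepth}{1}
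\tableofcontents
\end{footnotesize}

\section{Introduction}
Since the work of R.L.E. Schwarzenberger in the 1960s, vector bundles on projective space have been studied in two steps: one classifies the topological bundles, and then one asks which of them are algebraic. On $\cplx\PP^n$ with $n\leq 3$ they all are; see \cite{AR}. For large $n$ the opposite is expected, since R. Hartshorne's conjecture predicts that every algebraic bundle of rank $2$ splits \cite{Hartshorne}. The difficulty has been to find any condition on the topological type that distinguishes the algebraic bundles. This paper provides such a condition in positive characteristic.

To say what ``topological'' should mean over an arbitrary field $k$, write $\mathscr V_r(X)$ for the set of isomorphism classes of rank $r$ vector bundles on a smooth $k$-variety $X$, and consider the canonical map
\begin{equation}\label{eqn:comparison}
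\mathscr V_r(X)\longrightarrow [X,\Gr_r]_{\aone}
\end{equation}
to the set of maps from $X$ to the infinite Grassmannian in the Morel--Voevodsky homotopy category \cite{MV}. Elements of the target are called \emph{motivic vector bundles}, and those in the image are called \emph{algebraic}. The affine representability theorem of Morel, Schlichting and Asok--Hoyois--Wendt \cite[Theorem 1]{AHW} says that \eqref{eqn:comparison} is bijective for affine $X$. Consequently, a motivic vector bundle on $\PP^n$ is the same thing as a vector bundle on the affine variety $J^n$ of idempotent matrices of size $n+1$ and rank $1$. It is algebraic exactly when it descends along the affine space bundle $J^n\to\PP^n$.

We regard Chern classes on $\PP^n$ as integers. Our first result is the following.

\begin{thmintro}[See Theorem \ref{thm:splitting}]\label{thmintro:congruence}
Suppose $k$ is a field of characteristic $p$ and $E$ is a vector bundle of rank $r\geq 2$ on $\PP^n_k$, with Chern classes $c_1,\dots,c_r$. If
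\[
r<p\leq n-r+\frac{n-2}{r-1},
\]
then $x^r-c_1x^{r-1}+\dots+(-1)^rc_r$ is a product of linear factors in $\F_p[x]$. In particular, if $r=2$ and $3\leq p\leq 2n-4$, then $c_1^2-4c_2$ is a square modulo $p$.
\end{thmintro}

No stability hypothesis is imposed on $E$. For comparison, Schwarzenberger's integrality conditions \cite[Theorem 22.4.1]{Hirzebruch} force the discriminant $c_1^2-4c_2$ to be a square modulo the odd primes $p<n$, and they say nothing at primes $p\geq n$. At the characteristic, Theorem~\ref{thmintro:congruence} thus roughly doubles the classical range. For example, the discriminant $-12$ of H. Tango's bundle on $\PP^5$ in characteristic $2$ \cite{Tango} cannot occur on $\PP^5$ in characteristic $5$.

Motivic vector bundles need not satisfy the new congruences. By Bertrand's postulate, the interval $[n,2n-4]$ contains a prime for every $n\geq 5$, so the next two results apply in all these dimensions.

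\begin{thmintro}[See Theorem \ref{thm:nonalgebraic}]\label{thmintro:motivic}
Suppose $k$ is algebraically closed of characteristic $p$, where $5\leq n\leq p\leq 2n-4$. Then infinitely many motivic vector bundles of rank $2$ on $\PP^n_k$ are not algebraic.
\end{thmintro}

\begin{thmintro}[See Theorem \ref{thm:topological}]\label{thmintro:topological}
For every $n\geq 5$, there is a topological vector bundle of rank $2$ on $\cplx\PP^n$ with the following property: if it comes from a vector bundle on $\PP^n_{\mathfrak o}$ for a subring $\mathfrak o\subset\cplx$, then every prime in $[n,2n-4]$ is invertible in $\mathfrak o$. In particular, it has no model over the ring of all algebraic integers.
\end{thmintro}

The surjectivity of \eqref{eqn:comparison} over an arbitrary field was discussed by Asok, Fasel and Hopkins, who noted that they knew of no smooth variety for which it fails \cite[Introduction]{AFHplocal}. They also showed that the bundles proposed by E. Rees \cite{Rees} as candidates for non-algebraizable bundles on $\cplx\PP^n$ are motivic. More recently, Asok, Bachmann and Hopkins have announced that every topological bundle on $\cplx\PP^n$ has a unique motivic lift \cite{ABH}. The whole algebraizability problem for $\PP^n$ therefore lies in the map \eqref{eqn:comparison}. To our knowledge, no obstruction to lying in its image was previously known for $\PP^n$, in any rank or characteristic. The closest statements we know are the congruences of Benson and Pevtsova \cite[Theorem 5.3]{BP}, which concern the special bundles attached to certain modules of constant Jordan type.

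We emphasize that we do not settle the problem over $\cplx$. The bundle in Theorem~\ref{thmintro:topological} could still carry an algebraic structure with bad reduction at each of the primes in question, and our method does not exclude this.

The proof of Theorem~\ref{thmintro:congruence} has two ingredients. The first is the Cayley--Hamilton theorem. The Bernstein--Gelfand--Gelfand correspondence represents $E$ by a graded module $M$ over an exterior algebra $\Lambda$. The degree operator of $M$ and the generators of $\Lambda$ form a strict model for the Atiyah class of $E$, including the commutation relations studied by Kapranov \cite{Kapranov}. The vanishing of $\wedge^{r+1}E$ yields a trace identity for these operators, in the manner of Procesi and Razmyslov \cite{Procesi,Razmyslov}; its use to prove nilpotence is familiar from the work of Kimura \cite{Kimura}. The second ingredient, and the main new point, is that the nilpotence of the generators of $\Lambda$ can be made \emph{coherent} to an order of about $n/(r-1)$; see Proposition~\ref{prop:coherent}. Riemann--Roch computes the supertrace of a polynomial of degree at most $n$ in the degree operator. Each order of coherence gives access to one further degree, and in characteristic $p$ this eventually brings the relation $x^p=x$ within reach.

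\subsubsection*{Overview of sections}
Section~\ref{s:exterior} sets up a cochain model for the derived category of $\PP^n$. Section~\ref{s:cayleyhamilton} establishes the Cayley--Hamilton identities and their coherent form. Section~\ref{s:congruences} proves a general vanishing result for supertraces and deduces a refinement of Theorem~\ref{thmintro:congruence}, which gives new congruences in infinitely many dimensions for each odd $p$. These three sections use only elementary homological algebra and the Bernstein--Gelfand--Gelfand correspondence. Section~\ref{s:motivic} constructs motivic bundles that violate the congruences, and is the only place where $\aone$-homotopy theory is used.

\subsubsection*{Preliminaries/Notation}
Throughout, $k$ is a field and $n\geq 2$. Our vector spaces carry two $\Z$-gradings, a cohomological \emph{degree} and a \emph{weight}. The Koszul sign rule is applied to the degree only, and $X_j$ denotes the weight $j$ part of $X$. Let $V$ be a $k$-vector space with basis $a_0,\dots,a_n$, placed in degree $1$ and weight $1$. We write $\Lambda$ for its exterior algebra and $\m\subset\Lambda$ for the augmentation ideal. We write $\PP^n=\operatorname{Proj}S$, where $S=k[t_0,\dots,t_n]$ and the $t_i$ have degree $0$ and weight $-1$. The zero residue class counts as a square.

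\section{Modules over the exterior algebra and their cohomology}
\label{s:exterior}
In this section, we recall how $\Lambda$-modules give complexes of sheaves on $\PP^n$, and we fix a multiplicative model for the cohomology of these complexes. The one result beyond the definitions is Lemma~\ref{lem:edge}, which will be used to recognize when a class of degree $n$ vanishes.

\subsection{The Bernstein--Gelfand--Gelfand correspondence}

\begin{defn}
A \emph{$\Lambda$-complex} is a bigraded vector space $X$ with an operator $d$ of degree $1$ and weight $0$ and operators $\partial_0,\dots,\partial_n$ of degree $1$ and weight $1$, all of which square to zero and anticommute with one another. We let $a_i\in\Lambda$ act by $\partial_i$. A \emph{$\Lambda$-module} is a $\Lambda$-complex in which $d=0$ and degree equals weight. Morphisms preserve both gradings and commute with all the operators.
\end{defn}

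The Leibniz rule defines tensor products of $\Lambda$-complexes, with unit $k$. It also defines a $\Lambda$-module $\Hom(X,Y)$ of all linear maps between two finite-dimensional $\Lambda$-modules.

Let $\check C$ be the ordered \v Cech complex of the structure sheaf of $\A^{n+1}\setminus 0$ for the cover $\{t_i\neq 0\}$. The cup product makes $\check C$ a differential graded (dg) $S$-algebra. Its cohomology is $S$ in degree $0$, is spanned in degree $n$ by the Laurent monomials with all exponents negative, and vanishes in the other degrees. For a $\Lambda$-complex $X$, set
\[
L(X)=\Big(S\otimes X,\ d+\sum_i t_i\partial_i\Big),\qquad T(X)=\check C\otimes_S L(X),\qquad \HH^*(X)=H^*(T(X)).
\]
These differentials preserve weight. We reserve the notation $H^*(X)$ for cohomology with respect to $d$ alone. Note that
\begin{equation}\label{eqn:gap}
\HH^i(k)=0\quad\text{for }0<i<n.
\end{equation}
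If a $\Lambda$-module $X$ is an algebra on which the $\partial_i$ act by derivations, then $L(X)$ and $T(X)$ are dg $S$-algebras.

For a finite-dimensional $\Lambda$-module $X$, let $\mathscr L(X)$ be the complex of sheaves on $\PP^n$ with term $\O(j)\otimes X_j$ in degree $j$ and differential $\sum t_i\partial_i$. The functor $\mathscr L$ is symmetric monoidal and commutes with internal Homs. The weight $0$ part of $T(X)$ is the \v Cech complex computing the hypercohomology of $\mathscr L(X)$. We need only the following part of the correspondence.

\begin{thm}[{Bernstein--Gelfand--Gelfand \cite{BGG}; see also \cite{Coanda}}]\label{thm:bgg}
Every object of the bounded derived category of coherent sheaves on $\PP^n$ is isomorphic to $\mathscr L(M)$ for some finite-dimensional $\Lambda$-module $M$.
\end{thm}

\begin{defn}
A morphism $\alpha$ of finite-dimensional $\Lambda$-modules is \emph{null} if $\mathscr L(\alpha)$ is zero in the derived category.
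\end{defn}

Any composite of morphisms one of which is null is again null.

\begin{lem}\label{lem:null}
If $\alpha\colon X\to Y$ is null, then the induced map of dg $S$-modules $L(X)\to T(Y)$ is null-homotopic, and $\HH^*(X)\to\HH^*(Y)$ is zero.
\end{lem}

\begin{proof}
We have $\Hom_S(L(X),T(Y))=T(\Hom(X,Y))$. The cohomology of this complex in degree $0$ and weight $0$ is the group of morphisms $\mathscr L(X)\to\mathscr L(Y)$ in the derived category, which gives the first assertion. The second follows because $T(\alpha)$ is the composite $\check C\otimes_SL(X)\to\check C\otimes_ST(Y)\to T(Y)$.
\end{proof}

\subsection{An edge homomorphism}
Suppose the weights of a $\Lambda$-complex $X$ lie in an interval $[0,N]$. Then $X_0$ is a quotient $\Lambda$-complex of $X$ on which the $\partial_i$ vanish. The cohomology of $\check C_{n+1}$ is spanned by the class of $(t_0\cdots t_n)^{-1}$ in degree $n$. We therefore obtain a map
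\[
\varepsilon_X\colon\HH^n(X)_{n+1}\longrightarrow\HH^n(X_0)_{n+1}=H^0(X_0),
\]
which is natural in $X$.

\begin{lem}\label{lem:edge}
Suppose $X$ is a $\Lambda$-complex with weights in $[0,N]$.
\begin{itemize}[noitemsep,topsep=1pt]
\item[(i)] If $X_j=0$ for all $j>n$, then $\varepsilon_X$ is bijective.
\item[(ii)] If $H^n(X_j)=0$ for all $j>n$, then $\varepsilon_X$ is injective.
\end{itemize}
\end{lem}

\begin{proof}
The subcomplexes $X_{\geq j}$ give a finite filtration of the kernel of $T(X)_{n+1}\to T(X_0)_{n+1}$. Its successive quotients are the tensor products of complexes $\check C_{n+1-j}\otimes X_j$ for $j>0$. If $0<j\leq n$, then $\check C_{n+1-j}$ is acyclic, and (i) follows. If $j>n$, then $\check C_{n+1-j}$ has cohomology only in degree $0$, so the corresponding quotient has cohomology $S_{n+1-j}\otimes H^n(X_j)$ in degree $n$. Under the hypothesis of (ii), the kernel thus has no cohomology in degree $n$.
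\end{proof}

\section{Cayley--Hamilton identities and coherent nilpotence}
\label{s:cayleyhamilton}
In this section, we translate the rank of a vector bundle into identities among the endomorphisms of a corresponding $\Lambda$-module. Lemmas~\ref{lem:characteristic} and~\ref{lem:annihilation} are two specializations of a single trace identity. The main result is Proposition~\ref{prop:coherent}, which is obtained by applying the second of these repeatedly.

Until the end of Section~\ref{s:congruences}, we fix an integer $r\geq 2$ with $r!$ invertible in $k$, and a vector bundle $E$ of rank $r$ on $\PP^n$. Using Theorem~\ref{thm:bgg}, we also fix a finite-dimensional $\Lambda$-module $M$ with $\mathscr L(M)\cong E$ in the derived category.

\subsection{The trace identity}
Set $A=\End(M)$. The action on $M$ gives an algebra homomorphism $\Lambda\to A$, and $\partial_i$ acts on $A$ by the graded commutator with $a_i$. In particular, the $\partial_i$ kill the image of $\Lambda$. Hence $\Lambda\to T(A)$ is a homomorphism of dg algebras, where $\Lambda$ has zero differential. The supertrace $\str\colon A\to k$ is a morphism of $\Lambda$-modules.

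Let $\pi=\sum_{\sigma\in\Sigma_{r+1}}\operatorname{sgn}(\sigma)\sigma$ act on $M^{\otimes(r+1)}$, and define a morphism of $\Lambda$-modules
\[
\Phi\colon A^{\otimes r}\longrightarrow A,\qquad
\Phi(u_1\otimes\dots\otimes u_r)=\str_{1,\dots,r}\big(\pi\circ(u_1\otimes\dots\otimes u_r\otimes 1)\big),
\]
where $\str_{1,\dots,r}$ is the partial supertrace over the first $r$ factors. As in any symmetric monoidal category, the term indexed by $\sigma$ can be read off from its cycles. Each cycle not containing $r+1$ contributes the supertrace of the product of the $u_i$ along it, and the cycle containing $r+1$ contributes the product of the remaining $u_i$. The sign is $\operatorname{sgn}(\sigma)$ times the Koszul sign of the resulting reordering of the $u_i$.

\begin{lem}\label{lem:phi}
The morphism $\Phi$ is null.
\end{lem}

\begin{proof}
By construction, $\Phi$ factors through the endomorphism $\pi\circ(-)$ of $\End(M^{\otimes(r+1)})$. The functor $\mathscr L$ takes this endomorphism to composition with the antisymmetrizer of $E^{\otimes(r+1)}$. That antisymmetrizer vanishes because $E$ is locally free of rank $r$.
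\end{proof}

\begin{lem}\label{lem:characteristic}
Suppose $b\in A_0$ is killed by every product of $q+1$ of the operators $\partial_i$. Suppose $\chi\in k[x]$ is monic of degree $r$, and that its roots $\bar u_1,\dots,\bar u_r$ in an algebraic closure satisfy $\str(b^i)=\sum_\nu\bar u_\nu^i$ for $1\leq i\leq r$. Then $1\mapsto\chi(b)$ defines a null morphism $\Lambda/\m^{rq+1}\to A$.
\end{lem}

\begin{proof}
By the Leibniz rule, $1\mapsto b^{\otimes r}$ defines a morphism $\Lambda/\m^{rq+1}\to A^{\otimes r}$. Its composite with $\Phi$ is null by Lemma~\ref{lem:phi}, so it suffices to compute $\Phi(b^{\otimes r})$. There are $r!/(r-i)!$ cycles of length $i+1$ containing $r+1$, and each contributes $(-1)^ib^i$. By Newton's formulas, the signed sum over the permutations of the other $r-i$ letters is $(r-i)!\,e_{r-i}$, where $e_j$ is the $j$-th elementary symmetric function of the $\bar u_\nu$. Thus
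\[
\Phi(b^{\otimes r})=r!\sum_{i=0}^r(-1)^ie_{r-i}b^i=(-1)^rr!\,\chi(b),
\]
and $r!$ is invertible.
\end{proof}

\begin{lem}\label{lem:annihilation}
If $\eta\in\HH^i(A)$ with $0<i\leq n-r$ and $v_1,\dots,v_{r-1}\in V$, then $\eta\,v_1\cdots v_{r-1}=0$ in the ring $\HH^*(A)$.
\end{lem}

\begin{proof}
We first note that $V$ is central in $\HH^*(A)$ in the graded sense. Indeed, the graded commutator with $a_j$ on $T(A)$ is $\partial_j$. This operator is the commutator of $\partial/\partial t_j$ with the differential of $T(A)$, so it takes cocycles to coboundaries.

Represent $\eta$ by a cocycle. Since the $v_j$ are killed by $\partial_0,\dots,\partial_n$, the element $\eta\otimes v_1\otimes\dots\otimes v_{r-1}$ is a cocycle of $T(A^{\otimes r})$. Its image under $\Phi$ vanishes in $\HH^*(A)$, by Lemmas~\ref{lem:phi} and~\ref{lem:null}. We compute this image term by term.

The supertrace of a non-empty word in the $v_j$ is zero, since such a word has positive weight. The supertrace of a word involving $\eta$ is a class in $\HH^*(k)$ of degree between $i$ and $i+r-1$, and this vanishes by \eqref{eqn:gap}. Hence only the $r!$ cycles of length $r+1$ contribute. By centrality, each of them contributes $(-1)^r\eta\,v_1\cdots v_{r-1}$.
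\end{proof}

\subsection{Coherent nilpotence}
In this subsection we use ordinary finitely generated right modules over $\Lambda$, graded by weight. Call such a module $Z$ \emph{$j$-linear} if $\operatorname{Tor}_i^\Lambda(Z,k)$ is concentrated in weight $i+j$ for every $i$. A $j$-linear module is generated in weight $j$. Since $\Lambda$ is a Koszul algebra, $k$ is $0$-linear.

\begin{lem}\label{lem:linear}
If $Z$ is $j$-linear, then both $Z\m$ and the kernel of a minimal free cover of $Z$ are $(j+1)$-linear.
\end{lem}

\begin{proof}
The assertion about the kernel follows by truncating a minimal free resolution. The module $Z/Z\m$ is a sum of copies of $k$ in weight $j$, so the long exact sequence shows that $\operatorname{Tor}_i^\Lambda(Z\m,k)$ lies in weights $i+j$ and $i+j+1$. It also lies in weights at least $i+j+1$, because $Z\m$ lies in weights at least $j+1$.
\end{proof}

\begin{prop}\label{prop:coherent}
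Suppose $\ell\geq 0$ is an integer with $\ell(r-1)<n-r$. There is a complex
\[
G=\big(G^{(\ell+1)}\longrightarrow\dots\longrightarrow G^{(1)}\longrightarrow G^{(0)}=\Lambda\big)
\]
of finitely generated free right modules over $\Lambda$, graded by non-negative weights, with the following properties.
\begin{itemize}[noitemsep,topsep=1pt]
\item[(a)] For $0\leq i\leq\ell$, the homology at $G^{(i)}$ vanishes in all weights $\geq(i+1)r$.
\item[(b)] View $G$ as a right dg module over $\Lambda$ by placing $G^{(i)}_j$ in degree $j-i$. Then there is a morphism of right dg modules $\theta\colon G\to T(A)$ with $\theta(1)=1$.
\end{itemize}
\end{prop}

\begin{proof}
We construct the $G^{(i)}$ together with $(ir+1)$-linear submodules of cycles $Z^{(i)}\subset G^{(i)}$, starting with $Z^{(0)}=\m$. Given $Z^{(i)}$, the submodule $Z^{(i)}\m^{r-1}$ is its part of weight $\geq(i+1)r$, and is $(i+1)r$-linear by Lemma~\ref{lem:linear}. Let $d\colon G^{(i+1)}\to Z^{(i)}\m^{r-1}$ be a minimal free cover, and let $Z^{(i+1)}$ be its kernel. By the same lemma, $Z^{(i+1)}$ is $((i+1)r+1)$-linear. Property (a) holds by construction.

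On $G^{(0)}$, let $\theta$ be the homomorphism $\Lambda\to T(A)$. Suppose $\theta$ has been defined on $G^{(0)},\dots,G^{(i)}$ for some $i\leq\ell$, and let $\gamma$ belong to a homogeneous basis of $G^{(i+1)}$. Then $d\gamma$ is a sum of elements $z\,v_1\cdots v_{r-1}$, where $z\in Z^{(i)}$ has weight $ir+1$ and the $v_j$ lie in $V$. Each $\theta(z)$ is a cocycle of degree $i(r-1)+1$, and this degree lies between $1$ and $n-r$ by hypothesis. By Lemma~\ref{lem:annihilation}, $\theta(d\gamma)$ is a coboundary. Define $\theta(\gamma)$ to be a cochain bounding it, and extend to $G^{(i+1)}$ by linearity.
\end{proof}

\section{Congruences for Chern classes}
\label{s:congruences}
The goal of this section is Theorem~\ref{thm:splitting}, which contains Theorem~\ref{thmintro:congruence}. We first prove Theorem~\ref{thm:trace}, a vanishing result for supertraces that makes no reference to Chern classes; its proof combines Proposition~\ref{prop:coherent} with Lemma~\ref{lem:edge}. We then apply it to the polynomial provided by Lemma~\ref{lem:characteristic}.

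\subsection{A general vanishing result}
For a function $\varphi\colon\Z\to k$, set $\varphi^+(j)=\varphi(j+1)$ and $\delta\varphi=\varphi-\varphi^+$. Let $F_eR$ be the kernel of $\delta^{e+1}$ for $e\geq 0$, let $F_eR=0$ for $e<0$, and let $R=\bigcup_eF_eR$. The identity $\delta(\varphi\psi)=(\delta\varphi)\psi+\varphi^+\delta\psi$ shows that $F_eR\cdot F_{e'}R\subset F_{e+e'}R$.

Place $R$ in degree and weight $0$. Let $B=\Lambda\otimes R$ be the algebra generated by $\Lambda$ and $R$ subject to $\varphi v=v\varphi^+$ for $v\in V$. The graded commutators with the $a_i$ make $B$ a $\Lambda$-module; explicitly,
\[
\partial_i(\lambda\varphi)=a_i\lambda\,\delta\varphi\qquad(\lambda\in\Lambda,\ \varphi\in R).
\]
The subspaces $F_eB=\bigoplus_j\Lambda_j\otimes F_{e-j}R$ form a multiplicative filtration of $B$. Each $F_eB$ is stable under the $\partial_i$ and has weights in $[0,e]$.

Letting $\varphi\in R$ act on $M_j$ by the scalar $\varphi(j)$ gives a homomorphism of algebras and of $\Lambda$-modules $\rho\colon B\to A$. We abbreviate
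\[
\str(\varphi)=\str\rho(\varphi)=\sum_j(-1)^j(\dim M_j)\,\varphi(j).
\]

\begin{thm}\label{thm:trace}
Suppose $e\geq r$ and $\ell\geq 0$ are integers with $\ell(r-1)<n-e$. Suppose $\psi\in F_eR$ and $g\in F_{n+\ell-e}R$ satisfy the following conditions:
\begin{itemize}[noitemsep,topsep=1pt]
\item[(i)] the morphism $\Lambda/\m^{e+1}\to A$ sending $1$ to $\rho(\psi)$ is null;
\item[(ii)] the product $g\psi$ lies in $F_nR$.
\end{itemize}
Then $\str(g\psi)=0$.
\end{thm}

\begin{proof}
Set $N=n+\ell$ and $W=\Lambda/\m^{e+1}$, and let $\iota\colon W\to F_eB$ be the morphism of $\Lambda$-modules with $\iota(1)=\psi$. Let $G$ and $\theta$ be as in Proposition~\ref{prop:coherent}, which applies because $e\geq r$.

\emph{Step 1: a factorization of $T(\rho)$.} Let $C$ be the cone of the map $B\otimes W\to B$ given by $\beta\otimes\omega\mapsto\beta\,\iota(\omega)$. It is a $\Lambda$-complex and a left $B$-module, and the two structures are related by the Leibniz rule. Put
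\[
D=G\otimes_\Lambda C,
\]
where $\Lambda\subset B$ acts on $C$ by left multiplication. The $\partial_i$ kill $\Lambda\subset B$, so their action on $C$ makes $D$ a $\Lambda$-complex. It contains $B=G^{(0)}\otimes_\Lambda B$.

By (i) and Lemma~\ref{lem:null}, the map $L(W)\to T(A)$ induced by $\rho\iota$ is null-homotopic. Therefore the composite
\[
L(B)\otimes_SL(W)\longrightarrow L(B)\longrightarrow T(A)
\]
is null-homotopic as a map of left dg $L(B)$-modules. It follows that $L(B)\to T(A)$ extends to a map of left dg $L(B)$-modules $\kappa\colon L(C)\to T(A)$. Multiplication in $T(A)$ now gives a map of dg $S$-modules
\[
L(D)=G\otimes_\Lambda L(C)\longrightarrow T(A),\qquad\gamma\otimes c\longmapsto\theta(\gamma)\kappa(c).
\]
Extending it $\check C$-linearly, we obtain a map of complexes $T(D)\to T(A)$ whose restriction to $T(B)$ is $T(\rho)$.

\emph{Step 2: a subcomplex of bounded weight.} As a bigraded vector space,
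\[
D=(G\otimes R)\oplus(G\otimes R\otimes W[1]).
\]
Let $X\subset D$ be spanned by the following elements, where $\gamma\in G$ is homogeneous and $\omega\in W$:
\[
\gamma\otimes\varphi\quad(\varphi\in F_{N-\wt\gamma}R),\qquad\qquad
\gamma\otimes\varphi\otimes\omega\quad(\varphi\in F_{N-e-\wt\gamma}R).
\]
The differential of $G$ preserves weight, the filtration of $B$ is multiplicative and stable under the $\partial_i$, and $\iota(W)\subset F_eB$. Hence $X$ is a $\Lambda$-subcomplex of $D$. It contains $F_nB$. Its weights lie in $[0,N]$, because those of $W$ lie in $[0,e]$.

We claim that $\varepsilon_X$ is injective. By Lemma~\ref{lem:edge}(ii), it suffices to show that $H^n(X_{n+i})=0$ for $1\leq i\leq\ell$. The complex $X_{n+i}$ has the subcomplex $G_{n+i}\otimes F_{\ell-i}R$, with quotient
\[
\bigoplus_{0\leq c\leq e}G_{n+i-c}\otimes F_{\ell-i+c-e}R\otimes W_c[1].
\]
In both, the differential is induced by that of $G$. In degree $n$, the cohomology of the subcomplex is a sum of copies of the homology at $G^{(i)}$ in weight $n+i$. That of the quotient is a sum of copies of the homology at $G^{(i-1)}$ in weights at least $n+i-e$. Since $i(r-1)<n-e\leq n-r$, we have
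\[
n+i\geq(i+1)r\qquad\text{and}\qquad n+i-e\geq ir.
\]
Both groups thus vanish by Proposition~\ref{prop:coherent}(a), and the claim follows.

\emph{Step 3: conclusion.} By (ii) and Lemma~\ref{lem:edge}(i), there is a class $\xi\in\HH^n(F_nB)_{n+1}$ with $\varepsilon_{F_nB}(\xi)=g\psi$. The element $1\otimes g\otimes 1$ of $G\otimes R\otimes W[1]$ belongs to $X_0$, and its differential is $g\psi$. By Step~2, the image of $\xi$ in $\HH^n(X)$ is therefore zero. By Step~1, so is its image in $\HH^n(A)$, and hence so is its image under the morphism $\str\circ\rho\colon F_nB\to k$. By naturality of the edge homomorphism, $\varepsilon_k$ takes this last image to $\str(g\psi)$.
\end{proof}

\subsection{Splitting the Chern polynomial}
Let $s_1,\dots,s_r$ be the Chern roots of $E$, that is, the algebraic integers defined by
\[
\prod_\nu(x-s_\nu)=x^r-c_1x^{r-1}+\dots+(-1)^rc_r.
\]
Since $E\cong\mathscr L(M)$, we have $[E]=\sum_j(-1)^j(\dim M_j)[\O(j)]$ in $K_0(\PP^n)$. Comparing Chern characters in the rational Chow ring gives
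\begin{equation}\label{eqn:chern}
\sum_j(-1)^j(\dim M_j)f(j)=\sum_\nu f(s_\nu)\qquad\text{for all }f\in\Q[x]\text{ of degree at most }n.
\end{equation}
Theorem~\ref{thmintro:congruence} is the case $q=1$ of the next result.

\begin{thm}\label{thm:splitting}
Suppose $k$ has characteristic $p$ and $E$ is a vector bundle of rank $r$ on $\PP^n_k$, where $2\leq r<p$. Suppose $q\geq 1$ is a power of $p$ such that $q^i$ divides $c_i$ for all $i$ and
\begin{equation}\label{eqn:range}
q\big((r-1)(p+r-1)+r\big)<rn.
\end{equation}
Then the polynomial $\chi(x)=\sum_{i=0}^r(-1)^i(c_i/q^i)x^{r-i}$ is a product of linear factors in $\F_p[x]$.
\end{thm}

\begin{proof}
Set $e=rq$ and $\ell=\max(0,(p+r-1)q-n)$. Then $\ell(r-1)<n-e$. Indeed, for $\ell>0$ this is \eqref{eqn:range}, while for $\ell=0$ we have $n\geq(p+r-1)q>e$. In particular, $rq<n$.

The roots of $\chi$ are the algebraic integers $u_\nu=s_\nu/q$. Write $\bar u_\nu\in\overline{\F}_p$ for their reductions modulo a fixed prime above $p$. Let $b\in F_qR$ be the function $j\mapsto\binom jq \bmod p$. We have
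\[
\binom{qx}{q}=x\prod_{i=1}^{q-1}\frac{1-(q/i)x}{1-q/i}\equiv x\pmod{p\Z_{(p)}[x]}.
\]
Applying \eqref{eqn:chern} to $f=\binom xq^i$, we conclude that
\begin{equation}\label{eqn:powersums}
\str(b^i)=\sum_\nu\bar u_\nu^i\qquad\text{for }0\leq i\leq r.
\end{equation}
By Lemma~\ref{lem:characteristic}, applied to $\rho(b)$, the function $\psi=\chi(b)\in F_eR$ satisfies condition (i) of Theorem~\ref{thm:trace}.

For $0\leq j<r$, divide with remainder in $\F_p[x]$:
\[
(x^p-x)x^j=g_j\chi+h_j,\qquad\deg g_j\leq p-1,\quad\deg h_j\leq r-1.
\]
Then $g_j(b)\in F_{(p-1)q}R\subset F_{n+\ell-e}R$. Since $b$ takes values in $\F_p$, we have $b^p=b$, and therefore
\[
g_j(b)\psi=-h_j(b)\in F_{(r-1)q}R\subset F_nR.
\]
Theorem~\ref{thm:trace} now gives $\str(h_j(b))=0$. By \eqref{eqn:powersums}, this says that
\[
\sum_\nu(\bar u_\nu^p-\bar u_\nu)\,\bar u_\nu^j=\sum_\nu h_j(\bar u_\nu)=0\qquad\text{for }0\leq j<r.
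\]
Collect equal roots. The Vandermonde matrix of the distinct roots is invertible, so $m(\bar u^p-\bar u)=0$ for each root $\bar u$ of multiplicity $m$. As $1\leq m\leq r<p$, every root lies in $\F_p$.
\end{proof}

\begin{cor}\label{cor:ranktwo}
Suppose $k$ has odd characteristic $p$ and $E$ is a vector bundle of rank $2$ on $\PP^n_k$ with discriminant $\Delta=c_1^2-4c_2$. If $q\geq 1$ is a power of $p$ such that $q^2$ divides $\Delta$ and $q(p+3)<2n$, then $\Delta/q^2$ is a square modulo $p$. In particular, $\Delta$ is a square modulo $p$ whenever $p\leq 2n-4$.
\end{cor}

\begin{proof}
Twisting $E$ does not change $\Delta$, so we may assume that $q$ divides $c_1$. Then $q^2$ divides $c_2$, and Theorem~\ref{thm:splitting} applies.
\end{proof}

\begin{ex}
The bound cannot be replaced by $p\leq 2n-3$ in general. The null correlation bundle on $\PP^3$ exists in characteristic $3$ and has discriminant $-4$, which is not a square modulo $3$.
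\end{ex}

\begin{ex}
Suppose $Y\subset\PP^n_k$ is a local complete intersection of codimension $2$ and degree $d$, with $\omega_Y\cong\O_Y(m)$. If the characteristic satisfies $3\leq p\leq 2n-4$, then $(m+n+1)^2-4d$ is a square modulo $p$. Indeed, the Serre construction exhibits $Y$ as the zero scheme of a section of a rank $2$ bundle with $c_1=m+n+1$ and $c_2=d$.
\end{ex}

\begin{rem}
For each odd $p$, Corollary~\ref{cor:ranktwo} goes beyond Schwarzenberger's conditions in all the dimensions $q(p+3)/2<n<q(p+1)$. Those conditions say that $\sum_\nu(1+z)^{s_\nu}$ has integer coefficients in degrees at most $n$. Take Chern roots $\pm qu$, where $u^2$ is any integer. The series is then
\[
\sum_{i\geq 0}\tau_i\big((1+z)^q-1\big)^i,\qquad\text{where }\tau_i=\binom ui+\binom{-u}i\in\frac1{i!}\Z.
\]
For $i\leq p$ the number $\tau_i$ is $p$-integral; for $i=p$, this is because $p!\binom xp\equiv x^p-x$ is an odd polynomial modulo $p$. For $i>p$, the coefficients of $((1+z)^q-1)^i$ in degrees below $q(p+1)$ are divisible by $p^{i-p}$, and $i-p\geq v_p(i!)$. Thus Schwarzenberger's conditions hold at $p$ when $n<q(p+1)$, whether or not $u^2$ is a square modulo $p$.
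\end{rem}

\section{Non-algebraizability results for vector bundles}
\label{s:motivic}
In this section, we prove Theorems~\ref{thmintro:motivic} and~\ref{thmintro:topological}. In view of Corollary~\ref{cor:ranktwo}, it remains to construct motivic bundles with suitable discriminant. This is done in Proposition~\ref{prop:existence} by a standard method from topology: we extend over one cell at a time and remove each obstruction by a power map. The required control on the obstruction groups comes from \cite{AFHloc}.

\subsection{Motivic bundles with prescribed discriminant}
In this subsection $k$ is algebraically closed, of any characteristic. A motivic vector bundle on $\PP^n$ has Chern classes, pulled back from the Grassmannian; they agree with the usual ones on the image of \eqref{eqn:comparison}. A map $\PP^n\to BSL_2$ gives a motivic bundle of rank $2$ with $c_1=0$, by composition with $BSL_2\to BGL_2\simeq\Gr_2$.

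We use the following known results, in which $\bpi_j$ denotes the $\aone$-homotopy sheaves and $(-)_{-i}$ denotes $i$-fold contraction.
\begin{enumerate}[label=(\arabic*),noitemsep,topsep=1pt]
\item There is an equivalence $\A^i\setminus 0\simeq S^{i-1}\wedge\gm^{\wedge i}$ \cite[\S3.2]{MV}. For a pointed $\aone$-connected space $\mathscr X$ and $j\geq 1$, the group of pointed classes $S^j\wedge\gm^{\wedge i}\to\mathscr X$ is $(\bpi_j\mathscr X)_{-i}(k)$ \cite[Theorem 6.13]{Morel}.
\item The space $BSL_2$ is $\aone$-connected, $\bpi_jBSL_2\cong\bpi_{j-1}SL_2$, and $\bpi_1SL_2\cong\mathbf K_2^{MW}$ \cite[Chapters 6--8]{Morel}.
\item For $1\leq j\leq m-2$, the sheaf $\bpi_jSL_m$ is the Quillen $K$-theory sheaf $\mathbf K_{j+1}$. Moreover, $(\mathbf K_j)_{-i}=0$ for $i>j$ \cite[\S\S2--3]{AF}.
\item After inverting $(m-1)!$, the space $SL_m$ is equivalent to $\prod_{j=2}^m(\A^j\setminus 0)$, and this localization tensors the higher homotopy sheaves of these spaces with $\Z[1/(m-1)!]$ \cite[Theorem 5.2.1 and \S4]{AFHloc}. Since $SL_2\simeq\A^2\setminus 0$, the sheaf $\bpi_j(SL_2)[1/(m-1)!]$ is a direct summand of $\bpi_j(SL_m)[1/(m-1)!]$ for $j\geq 2$.
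\item For $j\geq 2$, the self-map of $S^j\wedge\gm^{\wedge i}$ that raises one factor to the $m$-th power has class $m_\epsilon\in GW(k)$. This class equals $m$, because $-1$ is a square in $k$ \cite[Lemma 3.14 and Corollary 6.43]{Morel}; see also \cite[\S2.1]{AFHplocal}.
\end{enumerate}

\begin{lem}\label{lem:obstruction}
For $i\geq 3$, every element of the group $\Gamma_i$ of pointed $\aone$-homotopy classes $\A^i\setminus 0\to BSL_2$ is killed by a power of $(i-1)!$.
\end{lem}

\begin{proof}
By (1) and (2), $\Gamma_i=(\bpi_{i-2}SL_2)_{-i}(k)$. For $i=3$, this is $K_{-1}^{MW}(k)=W(k)=\Z/2$. For $i\geq 4$, facts (3) and (4) with $m=i$ show that $\Gamma_i[1/(i-1)!]$ is a direct summand of $(\mathbf K_{i-1})_{-i}(k)[1/(i-1)!]=0$.
\end{proof}

\begin{prop}\label{prop:existence}
For all integers $n\geq 2$ and $u\geq 1$, there is a motivic vector bundle of rank $2$ on $\PP^n_k$ with $c_1=0$ and $c_2=m^2u$, for some integer $m\geq 1$ all of whose prime factors are smaller than $n$.
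\end{prop}

\begin{proof}
We construct a map $\PP^n\to BSL_2$ by induction on $n$. For $n=2$, let $Z\subset\PP^2$ consist of $u$ reduced points. Since $H^2(\PP^2,\O)=0$, the Serre construction gives a locally free extension of the ideal sheaf of $Z$ by $\O$. It has trivial determinant and $c_2=u$.

Suppose $n\geq 3$ and that $f\colon\PP^{n-1}\to BSL_2$ has $c_2=m^2u$, with $m$ as required for $n-1$. The space $\PP^n$ is covered by $\A^n$ and by the complement of the origin of $\A^n$, and the latter is a line bundle over $\PP^{n-1}$. Hence $\PP^n$ is the homotopy pushout of
\[
\ast\longleftarrow\A^n\setminus 0\stackrel{\varpi}{\longrightarrow}\PP^{n-1},
\]
where $\varpi$ is the projection. A map out of $\PP^{n-1}$ thus extends to $\PP^n$ as soon as its composite with $\varpi$ is homotopic to a constant map.

Since $BSL_2$ is $\aone$-connected, $f\varpi$ is represented by an element of $\Gamma_n$. By Lemma~\ref{lem:obstruction}, this element is killed by a power $m'$ of $(n-1)!$. Let $\mu$ denote the map raising every coordinate to the power $m'$, both on $\A^n\setminus 0$ and on $\PP^{n-1}$. Under the equivalence in (1), $\mu$ corresponds to the $m'$-th power map on each factor $\gm$. By (5), precomposition with $\mu$ is therefore multiplication by $(m')^n$ on $\Gamma_n$. It follows that $f\mu\varpi=f\varpi\mu$ is trivial, so $f\mu$ extends to $\PP^n$. The extension has $c_2=(mm')^2u$, because restriction from $CH^2(\PP^n)$ to $CH^2(\PP^{n-1})$ is bijective.
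\end{proof}

\subsection{Failure of algebraizability}

\begin{thm}\label{thm:nonalgebraic}
Suppose $k$ is algebraically closed of characteristic $p$, where $5\leq n\leq p\leq 2n-4$. Then the image of
\[
\mathscr V_2(\PP^n_k)\longrightarrow[\PP^n_k,\Gr_2]_{\aone}
\]
has infinite complement. Equivalently, infinitely many isomorphism classes of rank $2$ vector bundles on the affine variety $J^n$ are not pulled back from $\PP^n_k$.
\end{thm}

\begin{proof}
Choose $u\geq 1$ such that $-u$ is not a square modulo $p$. Proposition~\ref{prop:existence} gives a motivic bundle with discriminant $-4m^2u$, where $p$ does not divide $2m$. This discriminant is not a square modulo $p$, so the bundle is not algebraic by Corollary~\ref{cor:ranktwo}. As $u$ may be taken arbitrarily large, we obtain infinitely many values of $c_2$. The last assertion follows from the bijections $[\PP^n,\Gr_2]_{\aone}\cong[J^n,\Gr_2]_{\aone}\cong\mathscr V_2(J^n)$, the second of which is \cite[Theorem 1]{AHW}.
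\end{proof}

\begin{thm}\label{thm:topological}
For every $n\geq 5$, there is a topological complex vector bundle of rank $2$ on $\cplx\PP^n$ that is not induced by a vector bundle on $\PP^n_{\mathfrak o}$ for any subring $\mathfrak o\subset\cplx$ in which some prime $p\in[n,2n-4]$ is not invertible.
\end{thm}

\begin{proof}
By the Chinese remainder theorem, there is an integer $u\geq 1$ such that $-u$ is a non-square modulo every prime in $[n,2n-4]$. Apply Proposition~\ref{prop:existence} with $k=\cplx$. Complex realization gives a topological bundle on $\cplx\PP^n$ whose discriminant is a non-square modulo each of these primes.

Suppose this bundle is induced by a vector bundle $\mathscr E$ on $\PP^n_{\mathfrak o}$, and that a prime $p\in[n,2n-4]$ is not invertible in $\mathfrak o$. Then $\mathfrak o$ has a residue field of characteristic $p$. The Hilbert polynomial of the fibers of $\mathscr E$ is constant on the connected scheme $\Spec\mathfrak o$, and on projective space it determines the Chern classes. We thus obtain a rank $2$ bundle on $\PP^n$ in characteristic $p$ whose discriminant is not a square modulo $p$. This contradicts Corollary~\ref{cor:ranktwo}.
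\end{proof}

\end{document}
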